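\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examplecore}[theorem]{Example}
\newenvironment{example}{\begin{examplecore}}{\hspace*{\fill}$\square$\end{examplecore}}

\newcommand{\op}{\operatorname}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\pia}{\bm{\pi}^{\A^1}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf{K}^{\mathrm{M}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
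\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title{On Matsumoto's theorem for isotropic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 19C09 (20G15, 11E81)}
\keywords{isotropic groups, Schur multiplier, $\mathbb{A}^1$-fundamental group, zero-cycles, spin torsors}

\begin{abstract}
The paper determines the $\A^1$-fundamental group of every $\A^1$-connected isotropic simply connected simple group over a field of characteristic $0$. It is the sheaf of zero-cycles, with coefficients in Milnor--Witt $\op{K}_2$, on the variety of long root subgroups. In relative rank at least $2$ this computes the Schur multiplier of the group of rational points, extending Matsumoto's theorem from split groups. We deduce exactly when a conjecture of Morel and Sawant holds, and find stably trivial spin torsors for non-split quadratic forms. The proofs combine the stratification of the stack of torsors on the projective line with the motivic Freudenthal theorem.
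\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to describe the universal central extensions of isotropic simple algebraic groups. If $G$ is split, simple and simply connected and $F$ is an infinite field, Matsumoto's theorem \cite{Mat} identifies the Schur multiplier $\op{H}_2(G(F),\Z)$ with $\KM_2(F)$, or with $\KMW_2(F)$ if $G$ is symplectic. For non-split groups the picture is much less complete. Deodhar \cite{Deo} studied quasi-split groups and Rehmann \cite{Reh} linear groups over division algebras, both by generators and relations. Prasad and Raghunathan \cite{PR} treated topological extensions over local fields. Brylinski and Deligne \cite{BD} constructed a central extension by $\KM_2$ for every form of $G$.

The same problem is the first step in the homotopical classification of torsors. By \cite{AHW}, Nisnevich locally trivial torsors under an isotropic group over a smooth affine scheme can be classified by obstruction theory, and the first lifting class has coefficients in $\pia_1(G)$. For split spin groups this sheaf accounts for the Chern classes and Chow--Witt classes in Wendt's classification of rationally hyperbolic quadratic forms \cite{Wen17}. To treat other quadratic forms one needs to know it for non-split groups. Morel and Sawant \cite{MS} proved that Matsumoto's answer describes $\pia_1(G)$ for split $G$. They conjectured that the answer stays the same for all $\A^1$-connected isotropic groups \cite[Conjecture 10]{MS}.

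It turns out that the answer depends on the form of $G$, through a single projective variety. Let $Y\subset\PP(\op{Lie}G)$ be the variety of long root spaces, let $d=\dim Y$, and let $\sL=\mathcal{O}_Y(1)$. For a field extension $F/k$ put
\[
\op{A}_0(Y_F,\KMW_2,\sL)=\op{H}^d\bigl(Y_F,\KMW_{d+2}(\omega_Y\otimes\sL)\bigr).
\]
This group is generated by the groups $\KMW_2(F(y))$ for the closed points $y$ of $Y_F$, subject to the reciprocity laws along the curves in $Y_F$. The main result is the following.

\begin{theorem}
\label{thm:main}
Let $k$ be a field of characteristic $0$ and let $G$ be an isotropic, simply connected, absolutely almost simple $k$-group. Assume that $G$ is $\A^1$-connected. Then for all field extensions $F/k$ there is a natural isomorphism
\[
\pia_1(G)(F)\cong\op{A}_0(Y_F,\KMW_2,\sL),
\]
induced by an isomorphism of sheaves. There is also a natural surjection
\[
\op{H}_2(G(F),\Z)\longrightarrow\op{A}_0(Y_F,\KMW_2,\sL),
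\]
which is an isomorphism if $G_F$ has relative rank at least $2$.
\end{theorem}

Here $\A^1$-connectedness means that $G(F)$ is generated by unipotent elements for all $F$. It holds for the spin groups of all isotropic quadratic forms and for all exceptional groups of relative rank at least $2$, cf.\ Section~\ref{sec:prelims}. When $Y$ has a rational point the formula can be evaluated further, and this decides the conjecture of Morel and Sawant.

\begin{theorem}
\label{thm:explicit}
Let $G$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Suppose that $Y$ has a $k$-point, and let $Z$ be the variety of lines on $Y$ through it. Then
\[
\pia_1(G)(F)\cong\KMW_2(F)\Big/\sum_{z}\op{tr}_{F(z)/F}\op{I}^3(F(z)),
\]
where $z$ runs through the closed points of $Z_F$.
\item The Brylinski--Deligne $\KM_2$-torsor is the universal $\A^1$-covering of $G$ if and only if $Y$ has a zero-cycle of degree $1$ and contains a line over some extension of $k$ of odd degree.
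\item If $G$ has symplectic type, then $\pia_1(G)\cong\KMW_2$ if and only if $G$ is split.
\end{enumerate}
\end{theorem}

For example, the conjecture holds for $\op{Spin}(q)$, with $q$ isotropic and $\dim q\geq 7$, exactly if $q$ has Witt index at least $3$. In Witt index $2$ the failure gives rise to stably trivial spin torsors of arbitrarily large rank, cf.\ Section~\ref{sec:schur}.

The proof of Theorem~\ref{thm:main} does not use the classification of isotropic groups. Bachmann \cite{Bac19} identified the $\Gm$-loop space of $G$ with the affine Grassmannian. We replace the latter by a smooth stack of torsors on $\PP^1$. This stack has a contractible open stratum, a divisor fibered over $Y$, and no stratum of codimension $2$. It is therefore approximated by the Thom space of $\sL$, an algebraic counterpart of the generating varieties of Bott \cite{Bott}, cf.\ also \cite{LM}. This computes the contraction of $\pia_1(G)$. To recover the sheaf itself we use the suspension theorem of Asok, Bachmann and Hopkins \cite{ABH} and a surjectivity statement just outside its range. The passage to group homology in rank at least $2$ is due to V\"olkel and Wendt \cite{VW}.

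Three limitations should be pointed out. The characteristic is assumed to be $0$. In relative rank $1$ we do not know whether the second map in Theorem~\ref{thm:main} is always injective. For groups which are not $\A^1$-connected we determine $\pia_1(G)$ only up to birational sheaves, cf.\ Theorem~\ref{thm:sheaf}.

\subsection*{Conventions}
The base field $k$ has characteristic $0$. The letter $G$ denotes an isotropic, simply connected, absolutely almost simple $k$-group with Lie algebra $\fg$. Symplectic type means absolute type $\op{C}_n$ with $n\geq1$. Sheaves and their cohomology refer to the Nisnevich topology on smooth $k$-schemes, and sheaves are evaluated on field extensions of $k$ by passing to colimits.

\section{Preliminaries on isotropic groups}
\label{sec:prelims}

This section introduces the varieties which appear in the main results and explains the connectedness hypothesis.

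\begin{definition}
The \emph{adjoint variety} $Y\subset\PP(\fg)$ is the $k$-subvariety which over $\overline{k}$ becomes the unique closed $G$-orbit in the space of lines in $\fg$. We put $\sL=\mathcal{O}_Y(1)$. A \emph{line on $Y$} is a line of $\PP(\fg)$ contained in $Y$.
\end{definition}

The variety $Y$ is smooth, projective and geometrically connected. Its geometric points are the root spaces of long roots. It need not have a rational point, even though $G$ is isotropic.

\begin{example}
For $\op{Spin}(q)$ with $\dim q\geq5$, the adjoint variety parametrizes totally isotropic planes. For $\op{SL}_1(A)$ it is the projectivized cotangent bundle of the Severi--Brauer variety $\op{SB}(A)$. For the symplectic group of an algebra with involution $(A,\tau)$ it is $\op{SB}(A)$, embedded by $\mathcal{O}(2)$.
\end{example}

Suppose that $Y$ has a rational point $y_0$, spanned by $e\in\fg$. Completing $e$ to an $\mathfrak{sl}_2$-triple gives a subgroup $\op{SL}_2\subset G$ and a grading $\fg=\bigoplus_{j=-2}^2\fg_j$ with $\fg_2=ke$. The reduced subvariety $Z=Y\cap\PP(\fg_1)$ is smooth and projective, and it parametrizes the lines on $Y$ through $y_0$, cf.\ \cite{LaMa}. Pairing with $e$ under the Killing form defines a section $s$ of $\sL$.

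\begin{lemma}
\label{lem:cells}
The open set $U=\{s\neq0\}\subset Y$ is an affine space.
\begin{enumerate}
\item In symplectic type, $Z$ is empty and $\op{div}(s)$ is twice a prime divisor.
\item In all other types, $\op{div}(s)$ is reduced and has a dense open subset which is a Zariski locally trivial bundle of affine spaces over $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Bia{\l}ynicki-Birula decomposition of $Y$ for the cocharacter defining the grading; it exists over $k$, cf.\ \cite{Bro}. The stratum $Y_j$ of vectors whose lowest non-zero component has degree $j$ is a bundle of affine spaces over $Y\cap\PP(\fg_j)$. Thus $U=Y_{-2}$ is an affine space. The stratum $Y_{-1}$ is open in $Y\setminus U$, and the Weyl element of $\op{SL}_2$ identifies its base with $Z$.

The remaining claims can be checked over $\overline{k}$. Choose a Borel subgroup and a maximal torus such that $e$ spans the root space of the highest root $\theta$ and the grading is given by $\theta^\vee$. The Bruhat cells of codimension $1$ are the orbits of the root spaces of $s_\alpha(-\theta)$, for the simple roots $\alpha$ with $\langle\theta,\alpha^\vee\rangle>0$. By Chevalley's formula, $s$ vanishes on such a cell to order $\langle\theta,\alpha^\vee\rangle$. In symplectic type there is one such $\alpha$, the order is $2$, and all roots in $\fg_1$ are short. Otherwise the order is $1$. Then $s_\alpha(-\theta)=\alpha-\theta$ has degree $-1$, so all cells of codimension $1$ lie in $Y_{-1}$.
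\end{proof}

Let $G(F)^+\subset G(F)$ be the subgroup generated by unipotent elements. By Theorem~\ref{thm:rep} below and \cite[Section 5]{Gil}, we have $\pia_0(G)(F)=G(F)/G(F)^+$. Hence $G$ is $\A^1$-connected if and only if the Kneser--Tits problem has a positive answer for $G_F$ for all $F/k$. This is also equivalent to retract rationality of $G$ \cite[Th\'eor\`eme 5.9]{Gil}.

\begin{example}
\label{ex:connected}
The following isotropic groups are $\A^1$-connected, cf.\ \cite{Gil}: spin groups of quadratic forms, groups of symplectic type, special unitary groups of hermitian forms over quadratic extensions, and $\op{SL}_n(D)$ for $D$ of squarefree index. The same holds for all exceptional groups of relative rank at least $2$. The two indices of rank $2$ left open in \cite[Section 6]{Gil} are settled in \cite{PTW} and \cite{ACP}.
\end{example}

\section{Recollections on \texorpdfstring{$\A^1$}{A1}-homotopy theory}
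\label{sec:a1}

\subsection{Strictly \texorpdfstring{$\A^1$}{A1}-invariant sheaves}
\label{sec:morel}

The letter $\bM$ always denotes a strictly $\A^1$-invariant sheaf, and $\bM_{-n}$ its $n$-fold contraction. We use the following results of Morel \cite{Mor12}.

\begin{enumerate}
\item Strictly $\A^1$-invariant sheaves form an abelian category on which contraction is exact. They are unramified. In particular, such a sheaf is zero if it vanishes on all fields. The sheaf $\pia_n(\sX)$ of a pointed space is strictly $\A^1$-invariant if $n\geq2$, or if $n=1$ and it is abelian.
\item If $\sX$ is $\A^1$-connected, then $\pia_n(\Omega_{\Gm}\sX)\cong\pia_n(\sX)_{-1}$ for $n\geq1$. Passing to the component of the base point, this holds for every pointed $\sX$.
\item If $\sX$ is $\A^1$-$(n-1)$-connected, $n\geq1$, and $\pia_n(\sX)$ is abelian, then $\op{H}^n(\sX,\bM)\cong\op{Hom}(\pia_n(\sX),\bM)$.
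\item The cohomology of $\bM$ on a smooth scheme is computed by the Rost--Schmid complex. Therefore cohomology with supports of codimension $\geq c$ vanishes in degrees $<c$. For a line bundle $\sL$ on a smooth scheme $V$, with Thom space $\op{Th}(\sL)$, we have $\op{H}^1(\op{Th}(\sL),\bM)\cong\op{H}^0(V,\bM_{-1}(\sL))$.
\item For $n\geq1$ we have $\op{Hom}(\KMW_n,\bM)\cong\bM_{-n}(k)$. The kernel of $\KMW_n\to\KM_n$ is $\eta\KMW_{n+1}\cong\mathbf{I}^{n+1}$.
\end{enumerate}

A strictly $\A^1$-invariant sheaf $\bB$ is called \emph{birational} if $\bB_{-1}=0$. Its Rost--Schmid complex is then concentrated in degree $0$. So for a smooth scheme $X$, the group $\bB(X)$ is unchanged by passing to a dense open subset, and
\begin{equation}
\label{eq:bir}
\op{H}^i(X,\bB)=0\qquad\text{for } i>0.
\end{equation}

\subsection{Representability, loop spaces and suspension}

The next result is contained in \cite[Section 4]{AHW}. We write $F[\Delta^\bullet]$ for the simplicial ring of polynomial functions on the algebraic simplices.

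\begin{theorem}
\label{thm:rep}
For smooth affine $X$ there is a natural bijection $\op{H}^1_{\op{Nis}}(X,G)\cong[X,\op{B}_{\op{Nis}}G]_{\A^1}$. For every field extension $F/k$ and all $n\geq 0$ we have $\pia_n(G)(F)\cong\pi_nG(F[\Delta^\bullet])$.
\end{theorem}

Let $\op{Gr}$ be the affine Grassmannian of $G$, regarded as a sheaf on smooth schemes. The following is the main theorem of \cite{Bac19}.

\begin{theorem}
\label{thm:loops}
There is a pointed $\A^1$-weak equivalence between $\op{Gr}$ and the derived loop space $\Omega_{\Gm}G$.
\end{theorem}

For $p\geq q$, let $O(\op{S}^{p,q})$ be the weak cellular class of \cite{ABH}. It contains the spaces $\op{S}^{p-q}\wedge\Gm^{\wedge q}\wedge X_+$ for smooth $X$, it is closed under homotopy colimits, and its members are $\A^1$-$(p-q-1)$-connected. We need \cite[Theorem 1]{ABH}.

\begin{theorem}
\label{thm:freudenthal}
If $\sX\in O(\op{S}^{p,q})$ with $p-q\geq2$ and $q\geq2$, then the homotopy fiber of $\sX\to\Omega_{\PP^1}(\PP^1\wedge\sX)$ lies in $O(\op{S}^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.
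\end{theorem}

Since $a-2q>p-q$, this map is an isomorphism on $\pia_{p-q}$. Only this consequence will be used. It goes back to work of Bachmann and Yakerson \cite{BY,Bac23}.

\section{Zero-cycles and stabilization}
\label{sec:cycles}

In this section $V$ is a smooth projective $k$-scheme of pure dimension $d$ and $\sL$ is any line bundle on $V$. We compare the first homotopy sheaf of a suspended Thom space with its stable counterpart.

\begin{definition}
For $n\geq1$ put
\[
\bH_n(V,\sL)=\pia_3\bigl(\op{S}^2\wedge\Gm^{\wedge(n-1)}\wedge\op{Th}(\sL)\bigr).
\]
For $n\in\Z$ let $\bA_n(V,\sL)$ be the corresponding $\PP^1$-stable homotopy sheaf. The stabilization map is denoted by $\sigma_n\colon\bH_n(V,\sL)\to\bA_n(V,\sL)$. A trivial line bundle is omitted from the notation.
\end{definition}

The sheaves $\bA_n$ form a homotopy module, so $(\bA_n)_{-1}=\bA_{n-1}$. By Section~\ref{sec:morel},
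\begin{equation}
\label{eq:corep}
\op{Hom}(\bH_n(V,\sL),\bM)\cong\op{H}^0(V,\bM_{-n}(\sL)).
\end{equation}
Smashing with $\Gm$ gives a map $\varepsilon\colon\bH_1\to(\bH_2)_{-1}$ with $\sigma_1=(\sigma_2)_{-1}\circ\varepsilon$. By \eqref{eq:corep}, the assignment $\varphi\mapsto\varphi_{-1}\circ\varepsilon$ is a bijection
\begin{equation}
\label{eq:adj}
\op{Hom}(\bH_2,\bM)\cong\op{Hom}(\bH_1,\bM_{-1}).
\end{equation}

The stable sheaves have an explicit description. For trivial $\sL$ it is due to Ananyevskiy \cite{Ana}.

\begin{lemma}
\label{lem:cycles}
For a field extension $F/k$, the group $\bA_n(V,\sL)(F)$ is isomorphic to $\op{A}_0(V_F,\KMW_n,\sL):=\op{H}^d(V_F,\KMW_{d+n}(\omega_V\otimes\sL))$, that is, to the cokernel of the residue map
\[
\bigoplus_{x\in(V_F)_{(1)}}\KMW_{n+1}\bigl(F(x),\Omega^1_{F(x)/F}\otimes\sL_x\bigr)\longrightarrow\bigoplus_{y\in(V_F)_{(0)}}\KMW_n\bigl(F(y),\sL_y\bigr).
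\]
Covariant functoriality in $V$ corresponds to push-forward of zero-cycles.
\end{lemma}

\begin{proof}
By Atiyah duality, cf.\ \cite{Hoy}, the spectrum of $\op{Th}(\sL)$ is dual to the Thom spectrum of $-T_V-\sL$. Hence the group in question is a twisted stable cohomotopy group of $V_F$. In the spectral sequence of the Postnikov tower of the sphere spectrum, the $j$-th homotopy module contributes to it through cohomology of degree $d+j$. These modules vanish for $j<0$, and $V_F$ has no cohomology above degree $d$. So only the module for $j=0$ contributes, and this is $\KMW_*$ by Morel's theorem. The maps induced by morphisms of varieties are dual to Gysin maps, which act on zero-cycles by transfers.
\end{proof}

\begin{proposition}
\label{prop:stab}
The map $\sigma_n$ is an isomorphism for $n\geq2$ and an epimorphism for $n=1$.
\end{proposition}

\begin{proof}
An open cover trivializing $\sL$ exhibits $\op{Th}(\sL)$ as a homotopy colimit of spaces $\PP^1\wedge X_+$ with $X$ smooth. So the space defining $\bH_n$ lies in $O(\op{S}^{n+3,n})$. For $n\geq2$, Theorem~\ref{thm:freudenthal} applies to it and to all its $\PP^1$-suspensions. This proves the first claim.

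Let $\bQ$ be the cokernel of $\sigma_1$. We show first that $\bQ_{-1}=0$ and then that $\bQ=0$. All constructions commute with extension of the base field, so in each step it suffices to treat sections over $k$.

By Lemma~\ref{lem:cycles}, the group $\bA_0(V,\sL)(k)$ is generated by the images of the groups $\bA_0(y,\sL_y)(k)$ for the closed points $y=\op{Spec}E$ of $V$. Such a group consists of stable maps $\PP^1\to\op{Th}(\sL_y)$ over $k$. It is identified with the free $\op{GW}(E)$-module of rank $1$ of stable maps $\PP^1_E\to\op{Th}(\sL_y)$ over $E$. The identification extends scalars to $E$ and projects to the summand of the diagonal point of $\op{Spec}(E\otimes_kE)$, cf.\ \cite[Section 5]{Hoy}.

Choose a closed embedding $y\hookrightarrow\A^1$ and an isomorphism of its normal bundle with $\sL_y$. These give an unstable collapse map
\[
\PP^1\longrightarrow\PP^1/(\PP^1\setminus y)\simeq\op{Th}(\sL_y).
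\]
The corresponding map over $E$ is the collapse at a rational point. It is an equivalence, hence a generator of our $\op{GW}(E)$-module. Rescaling the chosen isomorphism by $v\in E^\times$ multiplies this generator by $\langle v\rangle$. The collapse maps therefore generate $\bA_0(y,\sL_y)(k)$ as a group. They all come from $(\bH_1)_{-1}(k)$, so $\bQ_{-1}=0$.

Thus $\bQ$ is birational. We finish with Suslin's rational contraction argument \cite[Section 2]{Sus}. After trivializing $\sL_y$, the sheaf $\bA_1(y,\sL_y)$ is $X\mapsto\KMW_1(X_E)$. So $\bQ(k)$ is generated by the images of the symbols $[u]$, for $u\in E^\times$ and varying $y$. Let $W\subset\A^1_k$ be the open set on which the norm of $1-t+tu$ is invertible. It contains $0$ and $1$. The symbol $[1-t+tu]\in\KMW_1(W_E)$ gives an element of $\bQ(W)=\bQ(\A^1)=\bQ(k)$. Its values at $1$ and $0$ are the images of $[u]$ and $[1]=0$. Hence $\bQ(k)=0$.
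\end{proof}

\section{Torsors on the projective line}
\label{sec:p1}

We return to the adjoint variety $Y$ and its line bundle $\sL$. The aim of this section is the following approximation of the affine Grassmannian.

\begin{proposition}
\label{prop:thom}
The space $\op{Gr}$ is $\A^1$-connected. There is a morphism $\op{Th}(\sL)\to\op{Gr}$ in the pointed $\A^1$-homotopy category which induces an isomorphism on $\op{H}^1(-,\bM)$ for every $\bM$.
\end{proposition}

Since $\op{Gr}$ is not a union of smooth varieties, we first replace it by a smooth stack. Let $\sB$ be the stack of \'etale $G$-torsors $\sE$ on $\PP^1$ with a trivialization along $\infty$. It is a smooth algebraic stack with tangent spaces $\op{H}^1(\PP^1,\op{ad}\sE(-\infty))$. Let $\sB^{\leq n}$ be the open substack on which $\dim\op{H}^1(\PP^1,\op{ad}\sE)\leq n$.

\subsection{The stratification}

By Grothendieck's theorem \cite{Gro}, every $G$-torsor on $\PP^1_{\overline{k}}$ is isomorphic to the torsor $\sE_\lambda$ induced from $\mathcal{O}(1)$ by a unique dominant cocharacter $\lambda$. We have
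\[
\delta(\lambda):=\dim\op{H}^1(\PP^1,\op{ad}\sE_\lambda)=\sum_{\alpha>0}\max(\langle\alpha,\lambda\rangle-1,0).
\]
In particular each $\sB^{\leq n}$ is quasi-compact. As before, $\theta$ is the highest root.

\begin{lemma}
\label{lem:gap}
We have $\delta(0)=0$, $\delta(\theta^\vee)=1$, and $\delta(\lambda)\geq3$ for all other dominant $\lambda$.
\end{lemma}

\begin{proof}
Since $G$ is simply connected, dominant cocharacters correspond to the double cosets of the finite Weyl group in the affine Weyl group. The number $\delta(\lambda)$ counts the affine root hyperplanes which strictly separate $0$ from $\lambda$. It is therefore the length of the shortest element $w$ of the double coset. If $w\neq1$, every reduced word for $w$ begins and ends with the affine simple reflection $s_0$. So $w$ cannot have length $2$, and it has length $1$ only if $w=s_0$. The double coset of $s_0$ corresponds to $\theta^\vee$.
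\end{proof}

A family of geometrically trivial torsors on $\PP^1$ is pulled back from its restriction to $\infty$. Hence $\sB^{\leq0}=\op{Spec}k$, and we take this as base point.

Let $\sB_r$ be the stack of torsors with a trivialization along the divisor $r\cdot\infty$. The group $G_r=G(k[t^{-1}]/t^{-r})$ acts on it by changing the trivialization. The map $\sB_r\to\sB$ is a torsor under the split unipotent group $K_r=\ker(G_r\to G)$, so it is an $\A^1$-weak equivalence over every open substack. For fixed $n$ and large $r$, the preimage $\sB_r^{\leq n}$ of $\sB^{\leq n}$ is a smooth scheme, cf.\ \cite{Wang}.

Over $\overline{k}$, the $G_r$-orbits on this scheme are indexed by the $\lambda$ with $\delta(\lambda)\leq n$. The tangent space at a point is $\op{H}^1(\op{ad}\sE(-r\cdot\infty))$, and the tangent space of the orbit is the image of $\op{Lie}G_r$ under the boundary map. So the normal space of the orbit is $\op{H}^1(\op{ad}\sE)$, and its codimension is $\delta(\lambda)$. In particular $\sB^{\leq0}$ is dense in $\sB$.

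\begin{lemma}
\label{lem:divisor}
There is a pointed $\A^1$-weak equivalence $\sB^{\leq1}\simeq\op{Th}(\sL)$.
\end{lemma}

\begin{proof}
Choose $r$ such that $X=\sB_r^{\leq1}$ is a scheme. The open subset $\sB_r^{\leq0}\cong K_r$ is an affine space. Its reduced complement $D$ is geometrically one orbit, hence a smooth divisor. By homotopy purity, $X$ is equivalent to the Thom space of the normal bundle $N_D$.

At every point of $D$, the bundle $\op{ad}\sE$ has exactly one summand $\mathcal{O}(2)$, and all other summands have smaller degree. So the spaces $\op{H}^0(\op{ad}\sE(-2\cdot\infty))$ form a line bundle $\mathscr{M}$ on $D$. Evaluation at $\infty$ embeds $\mathscr{M}$ as a subbundle of $\fg\otimes\mathcal{O}_D$ whose fibers are long root spaces. We obtain a $G_r$-equivariant morphism $p\colon D\to Y$ with $p^*\sL=\mathscr{M}^\vee$. By Serre duality and the Killing form, $\op{H}^1(\op{ad}\sE)$ is dual to $\op{H}^0(\op{ad}\sE(-2\cdot\infty))$. Thus $N_D\cong p^*\sL$.

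It remains to show that $p$ is an $\A^1$-weak equivalence, Nisnevich locally over $Y$. Evaluation at $\infty$ maps $\op{Aut}(\sE_{\theta^\vee})$ onto the parabolic subgroup stabilizing the highest root space. Therefore $K_r$ acts transitively on the geometric fibers of the smooth map $p$. A homogeneous space under a split unipotent group has a rational point, so $p$ has sections Nisnevich locally. Given a section over $V\to Y$, the orbit map $K_r\times V\to D\times_YV$ is a torsor under the stabilizer $H$, a smooth $V$-group with unipotent fibers. This torsor is again Nisnevich locally trivial. The homotopy $(a,h)\mapsto\exp(a\log h)$ contracts $H$ over $V$. So the orbit map is an $\A^1$-weak equivalence over $V$. The same is true of $K_r\times V\to V$, and the claim follows.
\end{proof}

\subsection{Comparison with the affine Grassmannian}

A point of $\op{Gr}$ is a torsor on $\PP^1$ with a trivialization over $\PP^1\setminus\{0\}$. Restricting the trivialization to $\infty$ gives a pointed map $\op{Gr}\to\sB$.

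\begin{lemma}
\label{lem:unif}
The map $\op{Gr}\to\sB$ is an $\A^1$-weak equivalence, and both spaces are $\A^1$-connected.
\end{lemma}

\begin{proof}
Let $F/k$ be a field extension and $\sE\in\sB(F)$. In characteristic $0$ every $G$-torsor on the affine line is constant \cite{RR}. Since $\sE$ is trivial at $\infty$, it is trivial on $\PP^1_F\setminus\{0\}$. So it comes from a point $x\in\op{Gr}(F)$.

As $G$ is isotropic, $\fg_F$ contains non-zero nilpotent elements. Their span is stable under the Zariski dense subgroup $G(F)$, hence equals $\fg_F$. The tangent space $\op{H}^1(\op{ad}\sE(-\infty))$ is a quotient of $\fg_F[t,t^{-1}]$. So it is spanned by the classes of finitely many elements $\xi_1,\dots,\xi_m$, each a power of $t$ times a nilpotent element of $\fg_F$. Consider
\[
f\colon\A^m_F\to\op{Gr}_F,\qquad(a_1,\dots,a_m)\mapsto\exp(a_1\xi_1)\cdots\exp(a_m\xi_m)\cdot x.
\]
The composite $\overline{f}\colon\A^m_F\to\sB_F$ is surjective on tangent spaces at the origin, hence smooth there.

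Let $R$ be the henselization of a local ring of a smooth $k$-scheme. It contains a copy of its residue field $F$. Given an object of $\sB(R)$, construct $\overline{f}$ for its closed fiber. By Hensel's lemma the object lifts along $\overline{f}$, and hence to $\op{Gr}(R)$. So $\op{Gr}\to\sB$ is a Nisnevich locally trivial torsor under the sheaf $\ker(G[t^{-1}]\to G)$. This sheaf is contracted by the substitution $t^{-1}\mapsto at^{-1}$, which proves the first claim.

For the second claim, the image under $\overline{f}$ of its smooth locus is open, so it meets the dense substack $\sB^{\leq0}$. As $F$ is infinite, some $a\in\A^m(F)$ maps to $\sB^{\leq0}$. The line through $0$ and $a$ connects $\sE$ to the base point. Thus $\pia_0(\sB)$ is trivial on all fields, and therefore trivial by \cite[Lemma 6.1.3]{Mor05}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thom}]
Let $n\geq1$ and let $r$ be large. By Lemma~\ref{lem:gap}, the complement of $\sB_r^{\leq1}$ in the smooth scheme $\sB_r^{\leq n}$ has codimension at least $3$. So $\op{H}^i(\sB^{\leq n},\bM)\to\op{H}^i(\sB^{\leq1},\bM)$ is bijective for $i\leq1$. Since $\sB$ is the union of the $\sB^{\leq n}$, the Milnor sequence gives the same statement for $\sB$ in place of $\sB^{\leq n}$. Now apply Lemmas~\ref{lem:divisor} and~\ref{lem:unif}.
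\end{proof}

\section{Results on \texorpdfstring{$\A^1$}{A1}-fundamental groups}
\label{sec:pi1}

We first prove the general formula, then evaluate it when $Y$ has a rational point, and finally compare it with the answer for split groups.

\subsection{The general formula}

\begin{theorem}
\label{thm:sheaf}
For every isotropic $G$ there is a morphism $\varphi\colon\bA_2(Y,\sL)\to\pia_1(G)$ with birational kernel and cokernel. If $G$ is $\A^1$-connected, then $\varphi$ is an isomorphism, and for every strictly $\A^1$-invariant sheaf $\bM$ we have
\[
\op{H}^1(G,\bM)\cong\op{H}^0(Y,\bM_{-2}(\sL)).
\]
\end{theorem}

\begin{proof}
Put $\bm\pi=\pia_1(G)$, and omit $(Y,\sL)$ from the notation. The sheaf $\bm\pi$ is abelian because $G$ is a group. By Theorem~\ref{thm:loops} we have $\pia_1(\op{Gr})\cong\bm\pi_{-1}$. Proposition~\ref{prop:thom} and \eqref{eq:corep} then give natural bijections
\[
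\op{Hom}(\bm\pi_{-1},\bM)\cong\op{H}^1(\op{Gr},\bM)\cong\op{H}^1(\op{Th}(\sL),\bM)\cong\op{Hom}(\bH_1,\bM).
\]
These come from an isomorphism $b\colon\bH_1\to\bm\pi_{-1}$. By \eqref{eq:adj} there is a morphism $\varphi\colon\bH_2\to\bm\pi$ with $\varphi_{-1}\circ\varepsilon=b$.

By Proposition~\ref{prop:stab} we may identify $\bH_2$ with $\bA_2$, and then $\varepsilon=\sigma_1$ is an epimorphism. It is also a monomorphism, because $b$ is. Hence $\varepsilon$ and $\varphi_{-1}$ are isomorphisms. Since contraction is exact, the kernel $\bB$ and the cokernel $\bB'$ of $\varphi$ are birational.

Now assume that $G$ is $\A^1$-connected, so that $\op{Hom}(\bm\pi,\bM)=\op{H}^1(G,\bM)$. As $G$ is a smooth scheme, \eqref{eq:bir} gives $\op{Hom}(\bm\pi,\bB')=0$. Therefore $\bB'=0$. The exact sequence $0\to\bB\to\bA_2\to\bm\pi\to0$ yields an exact sequence
\[
\op{Hom}(\bm\pi,\bA_2)\longrightarrow\op{Hom}(\bm\pi,\bm\pi)\longrightarrow\op{H}^2(G,\bB)=0.
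\]
So $\varphi$ has a section, and $\bB$ is a direct summand of $\bA_2$. But \eqref{eq:corep} shows that $\op{Hom}(\bA_2,\bB)=\op{H}^0(Y,\bB_{-2}(\sL))=0$. Hence $\bB=0$. The last assertion is \eqref{eq:corep}.
\end{proof}

\subsection{Adjoint varieties with a rational point}

\begin{proposition}
\label{prop:pointed}
Suppose that $Y$ has a rational point, and let $Z$ be the variety of lines through it. There is an exact sequence of sheaves
\[
\bA_3(Z)\xrightarrow{\ \eta\circ\op{tr}\ }\KMW_2\longrightarrow\bA_2(Y,\sL)\longrightarrow0,
\]
where $\op{tr}\colon\bA_3(Z)\to\KMW_3$ is induced by $Z\to\op{Spec}k$. Consequently,
\[
\op{A}_0(Y_F,\KMW_2,\sL)\cong\KMW_2(F)\Big/\sum_{z\in(Z_F)_{(0)}}\op{tr}_{F(z)/F}\op{I}^3(F(z)).
\]
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{lem:cells}. The second map is induced by a rational point of $U$, where $s$ trivializes $\sL$. By Proposition~\ref{prop:stab} and \eqref{eq:corep}, it suffices to show for every $\bM$ the exactness of
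\[
0\longrightarrow\op{H}^0(Y,\bM_{-2}(\sL))\longrightarrow\bM_{-2}(k)\xrightarrow{\ a\mapsto(\eta a)|_Z\ }\op{H}^0(Z,\bM_{-3}).
\]
A section of $\bM_{-2}(\sL)$ on $Y$ is determined by its restriction to the affine space $U$. There it has the form $a\otimes s$ with $a\in\bM_{-2}(k)$. Conversely, $a\otimes s$ extends to $Y$ if and only if its residues along the components of $\op{div}(s)$ vanish.

Let $C$ be such a component, with multiplicity $m$ and uniformizer $\varpi$. In the local trivialization $\varpi^{-m}s$ of $\sL$, our section is $\langle\varpi^m\rangle a$. In symplectic type we have $m=2$, so there is no condition; and $Z$ is empty. Otherwise $m=1$, and $\langle\varpi\rangle a=a+[\varpi]\eta a$ has residue $\eta a\in\bM_{-3}(k(C))$. By Lemma~\ref{lem:cells} the components $C$ correspond to the components $Z'$ of $Z$, and $k(C)$ is purely transcendental over $k(Z')$. So $\op{H}^0(Z',\bM_{-3})$ injects into $\bM_{-3}(k(C))$. This proves exactness. The formula for sections over $F$ follows from Lemma~\ref{lem:cycles} and $\eta\KMW_3=\mathbf{I}^3$.
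\end{proof}

In many cases where $Y$ has no rational point, the quadratic information disappears altogether.

\begin{corollary}
\label{cor:milnor}
Suppose that $Y_E$ contains a line for every field extension $E/k$ with $Y(E)\neq\emptyset$. Then $\op{A}_0(Y_F,\KMW_2,\sL)\cong\op{A}_0(Y_F,\KM_2):=\op{H}^d(Y_F,\KM_{d+2})$.
\end{corollary}

\begin{proof}
The natural map is surjective, and its kernel is generated by the groups $\op{I}^3(E)$ at the closed points $y=\op{Spec}E$ of $Y_F$. The map from $\op{I}^3(E)$ factors through $\op{A}_0(Y_E,\KMW_2,\sL)$. Since $G(E)$ acts transitively on $Y(E)$, there is a line through every $E$-point. So the latter group is $\KM_2(E)$ by Proposition~\ref{prop:pointed}, and $\op{I}^3(E)$ maps to zero in it.
\end{proof}

\subsection{The conjecture of Morel and Sawant}

Let $G$ be $\A^1$-connected. Reduction modulo $\eta$, followed by the norm maps of Milnor K-theory, defines a morphism of homotopy modules $\bA_*(Y,\sL)\to\KM_*$. Denote its component of degree $2$ by
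\[
\nu\colon\pia_1(G)\cong\bA_2(Y,\sL)\longrightarrow\KM_2.
\]
By Theorem~\ref{thm:sheaf} we have $\op{H}^1(G,\KM_2)\cong\op{H}^0(Y,\Z)=\Z$. At each geometric point of $Y$ the map $\nu$ restricts to the projection $\KMW_2\to\KM_2$, so it corresponds to $1$. The Brylinski--Deligne torsor also generates $\op{H}^1(G,\KM_2)$, cf.\ \cite[Section 4]{BD}. Hence it is the universal $\A^1$-covering exactly if $\nu$ is an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Part (1) combines Theorem~\ref{thm:sheaf} and Proposition~\ref{prop:pointed}.

For (2), let $\mathbf{N}=\ker\nu$. Over a base field where $Y$ has a rational point, Proposition~\ref{prop:pointed} shows that $\nu$ is surjective and gives an exact sequence
\begin{equation}
\label{eq:kernel}
\bA_3(Z)\longrightarrow\mathbf{I}^3\longrightarrow\mathbf{N}\longrightarrow0.
\end{equation}

Suppose that $\nu$ is an isomorphism. The image of $\nu_{-2}$ on $k$-sections is the subgroup of $\Z$ generated by the degrees of the closed points of $Y$. So $Y$ has a zero-cycle of degree $1$, and in particular a point over an extension $E$ of odd degree. Contracting \eqref{eq:kernel} three times over $E$, we see that the Witt group $\op{W}(E)$ is generated by transfers from closed points of $Z$. Transfers along extensions of even degree have even rank. So $Z$ has a closed point of odd degree, which gives the required line.

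Conversely, suppose that both conditions hold. The kernel and cokernel of $\nu$ are components of homotopy modules, so they have transfers satisfying the projection formula. The cokernel is killed by the degree of every closed point of $Y$, hence vanishes. Let $J\subset\op{GW}(k)$ be the annihilator of $\mathbf{N}$ and let $h$ be the hyperbolic plane. If $\op{Spec}E$ is a closed point of $Y$, then $h$ kills $\mathbf{N}$ over $E$ by \eqref{eq:kernel}. So $J$ contains $\op{tr}_{E/k}(h)=[E:k]h$, and therefore $h\in J$. Let $E_0/k$ be an extension of odd degree over which $Y$ contains a line. By \eqref{eq:kernel} the sheaf $\mathbf{N}$ vanishes over $E_0$, so $J$ contains $\op{tr}_{E_0/k}\op{GW}(E_0)$. This ideal surjects onto $\op{W}(k)=\op{GW}(k)/(h)$, because the Scharlau transfer is surjective in odd degree. Thus $1\in J$ and $\mathbf{N}=0$.

For (3), if $G$ is split then $Y$ has a rational point and $Z$ is empty, so $\pia_1(G)\cong\KMW_2$. Conversely, such an isomorphism provides an epimorphism $\pia_1(G)\to\KM_2$. This is a multiple of $\nu$, so $\nu$ is an epimorphism as well. As above, $Y=\op{SB}(A)$ then has a zero-cycle of degree $1$. Hence $A$ is split, and so is $G$.
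\end{proof}

\section{Fundamental groups vs Schur multipliers}
\label{sec:schur}

It remains to relate the sheaves of Section~\ref{sec:pi1} to groups of rational points, and to work out examples.

\subsection{Comparison with group homology}

In rank at least $2$ the next statement is due to V\"olkel and Wendt \cite{VW}. We include the argument, which also covers rank $1$.

\begin{proposition}
\label{prop:h2}
Let $G$ be $\A^1$-connected and let $F/k$ be a field extension. Then $G(F)$ is perfect, and there is a natural surjection $\op{H}_2(G(F),\Z)\to\pia_1(G)(F)$. It is bijective if $G_F$ has relative rank at least $2$.
\end{proposition}

\begin{proof}
Choose a non-trivial cocharacter $\lambda$ of $G_F$, with associated opposite unipotent groups $U^\pm$. For an $F$-algebra $R$, let $E(R)\subset G(R)$ be generated by $U^\pm(R)$. The element $\lambda(2)$ acts on the graded pieces of $U^\pm(R)$ by scalars different from $1$. So $E(R)$ lies in the commutator subgroup of $G(R)$. In particular $G(F)=G(F)^+=E(F)$ is perfect.

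By Theorem~\ref{thm:rep}, the space $\op{B}G(F[\Delta^\bullet])$ is simply connected with second homology group $\pia_1(G)(F)$. Consider the spectral sequence
\[
\op{E}^1_{p,q}=\op{H}_q(G(F[\Delta^p]),\Z)\Longrightarrow\op{H}_{p+q}(\op{B}G(F[\Delta^\bullet]),\Z).
\]
The row $q=0$ is constant. The inclusion $G(F)\to G(F[t])$ is an isomorphism on homology by \cite{Wen14}. Hence $\op{E}^1_{1,1}=0$ and $\op{E}^2_{0,2}=\op{H}_2(G(F),\Z)$. We obtain an exact sequence
\[
\op{E}^2_{2,1}\longrightarrow\op{H}_2(G(F),\Z)\longrightarrow\pia_1(G)(F)\longrightarrow0.
\]
In rank at least $2$, Stavrova \cite{Sta} proved that $G(F[x,y])=G(F)\cdot E(F[x,y])$. This group is therefore perfect, and $\op{E}^1_{2,1}=0$.
\end{proof}

Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:sheaf}, Lemma~\ref{lem:cycles} and Proposition~\ref{prop:h2}.

\begin{remark}
If $G$ is $\A^1$-connected of rank at least $2$, the functor $F\mapsto\op{H}_2(G(F),\Z)$ thus acquires transfers and residue maps. For instance, the Rost--Schmid complex of the affine line becomes an exact sequence
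\[
0\to\op{H}_2(G(F),\Z)\to\op{H}_2(G(F(t)),\Z)\to\bigoplus_{x\in(\A^1_F)_{(0)}}\op{A}_0(Y_{F(x)},\KMW_1,\sL)\to0.
\]
\end{remark}

\subsection{Examples of Schur multipliers}

\begin{example}
\label{ex:spin}
Let $q=\mathbb{H}^{\perp2}\perp q_0$ be a quadratic form of dimension at least $5$. Then $Z$ is the product of $\PP^1$ and the projective quadric of $q_0$. Hence
\[
\op{H}_2(\op{Spin}(q)(k),\Z)\cong\KMW_2(k)\Big/\sum_E\op{tr}_{E/k}\op{I}^3(E),
\]
where $E$ runs through the finite extensions over which $q_0$ is isotropic. In Witt index at least $3$ this is $\KM_2(k)$.

Now let $q$ be any isotropic form with $\dim q\geq7$. By Springer's theorem, its Witt index does not change in extensions of odd degree. So the condition of Theorem~\ref{thm:explicit}(2) holds exactly in Witt index at least $3$. In Witt index $2$ the conjecture of \cite{MS} fails even though the group contains the subgroup $\op{SL}_2$ of a long root, as assumed in its third part.
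\end{example}

\begin{example}
Let $G$ be the special unitary group of a hermitian form of Witt index at least $2$ over a quadratic field extension $K/k$. Then $Z$ is a projective space over $K$, and
\[
\op{H}_2(G(k),\Z)\cong\KMW_2(k)/\op{tr}_{K/k}\op{I}^3(K).
\]
Next let $D$ be a central division algebra of squarefree index and $n\geq3$. The group $\op{SL}_n(D)$ splits over every field where $Y$ has a point, so Corollary~\ref{cor:milnor} applies. The group $\op{A}_0(-,\KM_2)$ is unchanged by passing to projective bundles, so
\[
\op{H}_2(\op{SL}_n(D),\Z)\cong\op{A}_0(\op{SB}(D),\KM_2).
\]
This agrees with the description of $\op{K}_2(D)$ in prime index by Merkurjev and Suslin \cite{MeSu}.
\end{example}

\begin{example}
Let $G$ be exceptional of relative rank at least $2$. The existence of points and lines on $Y$ can be read off from the tables in \cite{Tits}. There is a line on $Y$ over $k$, and hence $\op{H}_2(G(k),\Z)\cong\KM_2(k)$, unless the index is one of
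\[
{}^1\op{E}_{6,2}^{28},\qquad{}^2\op{E}_{6,2}^{16'},\qquad\op{E}_{7,2}^{31},\qquad\op{E}_{7,3}^{28},\qquad\op{E}_{8,2}^{66}.
\]
In the first case $G$ is the group of the projective plane over an octonion division algebra. It splits as soon as $Y$ has a point, so its Schur multiplier is $\op{A}_0(Y,\KM_2)$. In the other four cases $Y$ has a rational point and Theorem~\ref{thm:explicit}(1) applies. For the group $\op{E}_{7,3}^{28}$ attached to an octonion division algebra, the sum in that formula runs over the finite splitting fields of the algebra.
\end{example}

\begin{example}
Let $k$ be a number field, and let $G$ be $\A^1$-connected of rank at least $2$ with $Y(k)\neq\emptyset$. For every number field $E$, the signatures identify $\op{I}^3(E)$ with a sum of copies of $8\Z$, one for each real place. The transfer adds up the signatures above a given place. The variety $Z$ has a closed point with a real place above $v$ exactly if $Z(k_v)\neq\emptyset$. So there is an exact sequence
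\[
0\to\Z^m\to\op{H}_2(G(k),\Z)\to\KM_2(k)\to0,
\]
where $m$ is the number of real places $v$ with $Z(k_v)=\emptyset$.
\end{example}

\subsection{Stably trivial spin torsors}

We end with the question of \cite{Wen17}, now for an arbitrary isotropic quadratic form $q$ over $k$ with $\dim q\geq5$. Call a $\op{Spin}(q)$-torsor \emph{stably trivial} if the induced $\op{Spin}(q\perp\mathbb{H}^{\perp r})$-torsor is trivial for some $r$. Let $\op{Q}_4$ be the split affine quadric of dimension $4$, which is equivalent to $\op{S}^2\wedge\Gm^{\wedge2}$ by \cite{ADF}.

\begin{corollary}
Let $X$ be a smooth affine scheme of dimension at most $2$, or let $X=\op{Q}_4$. Then
\[
\op{H}^1_{\op{Nis}}(X,\op{Spin}(q))\cong\op{H}^2(X,\bA_2(Y,\sL)),
\]
and a torsor is stably trivial if and only if $\nu$ maps its class to $0\in\op{CH}^2(X)$.
\end{corollary}

\begin{proof}
The space $\op{B}_{\op{Nis}}\op{Spin}(q)$ is $\A^1$-simply connected, and its second homotopy sheaf is $\bA_2(Y,\sL)$. Strictly $\A^1$-invariant sheaves have no cohomology on $X$ above degree $2$. So the bijection follows from Theorem~\ref{thm:rep} and the Postnikov tower. The stabilization homomorphisms have Dynkin index $1$, so they are compatible with $\nu$ up to sign. For $r\geq2$, the map $\nu$ of $\op{Spin}(q\perp\mathbb{H}^{\perp r})$ is an isomorphism by Example~\ref{ex:spin}.
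\end{proof}

\begin{example}
Let $q=\mathbb{H}^{\perp2}\perp q_0$. Contracting the sequence of Proposition~\ref{prop:pointed} twice shows that the stably trivial elements of $\op{H}^1_{\op{Nis}}(\op{Q}_4,\op{Spin}(q))$ correspond to
\[
\op{I}(k)\Big/\sum_E\op{tr}_{E/k}\op{I}(E),
\]
with $E$ as in Example~\ref{ex:spin}. If $\dim q_0=1$ the sum is empty, and we recover the $\op{Spin}(5)$-torsors on $\op{Q}_4$ found in \cite{Wen17}. For split forms these examples disappear in rank $6$. For a definite form $q_0$ over $\mathbb{R}$, on the other hand, the quotient is infinite cyclic, whatever the rank of $q_0$.
\end{example}

\end{document}
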